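\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\hor}{hor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\title{Combinatorial Cycles, Dehn Twists, and Stable Commutator Length}
\author{Claude}
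\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The stable commutator length of a Dehn twist on the closed surface of genus two is shown to be $1/15$ if the curve is nonseparating and $3/5$ if it is separating. The value for a nonseparating twist in the hyperelliptic mapping class group is found in every genus. As a corollary, the Szpiro inequality for hyperelliptic fibrations is obtained with its best constant.

The proof uses the analogue of Witten's cycle in the space of quadratic differentials, namely the locus where the horizontal foliation has a degenerate vertex. Along the hyperelliptic locus this cycle splits into two parts. We intersect each part, at the chain level, with rectangles built from triples of measured foliations, and show that the local intersection numbers are never negative. This yields two quasimorphisms of controlled defect. One is extremal for the nonseparating twists, and the other for the separating twist in genus two.
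\end{abstract}

\section{Introduction}

The mapping class group $\Mod_g$ of a closed surface is generated by Dehn twists, and these are the local monodromies of degenerating curves. How many nodes a family of curves can acquire over a given base is therefore closely tied to how efficiently a power of a twist can be written as a product of commutators. The asymptotic form of this quantity is the stable commutator length
\[
\scl(x)=\lim_{m\to\infty}\frac{\mathrm{cl}(x^m)}{m},
\]
where $\mathrm{cl}$ denotes the least number of commutators needed.

The growth of $\mathrm{cl}(t^m)$ for a Dehn twist $t$ is the subject of a problem of Mess \cite[Problem 2.13]{kirby}. In genus one $\scl(t)=1/12$. For $g\geq2$, Endo and Kotschick \cite{ek} and Korkmaz \cite{korkmaz} proved $\scl(t)\geq 1/(18g-6)$ using Seiberg--Witten theory. Upper bounds were given in \cite{korkmaz,kotschick,monden1,cms,monden2}. For a twist about a boundary component, Baykur, Korkmaz and Monden found the exact value $1/2$ \cite{bkm}. To our knowledge, no exact value has been known for any Dehn twist on a closed surface of genus at least two.

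The estimates come closest in the hyperelliptic mapping class group $H_g$, which for $g=2$ is all of $\Mod_2$. Let $t_0\in H_g$ be the twist about a symmetric nonseparating curve, and let $t_h$ be the twist about a symmetric curve cutting off genus $h$. The Meyer function gives the lower bounds below \cite{monden1}, and the upper bound is due to Calegari, Monden and Sato \cite{cms}:
\[
\frac{1}{4(2g+1)}\leq\scl(t_0)\leq\frac{g}{2(g+1)(2g+1)},
\qquad
\frac{h(g-h)}{g(2g+1)}\leq\scl(t_h).
\]
Further quasimorphisms, coming from signatures of cyclic covers, are studied in \cite{cms}.

\subsection{Results and Methods}

Our main result determines the stable commutator length of every Dehn twist in genus two, and that of $t_0\in H_g$ in every genus.

\begin{mainthm}
\textup{(a)} In $\Mod_2$,
\[
\scl(t_0)=\frac1{15},\qquad \scl(t_1)=\frac35 .
\]
More generally, a product of $m_0$ nonseparating and $m_1$ separating positive twists about disjoint, possibly parallel, curves has stable commutator length
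\begin{equation}\label{eq:genus2}
\max\Big\{\frac{2m_0+9m_1}{30},\ \frac{m_0+12m_1}{20}\Big\}.
\end{equation}

\textup{(b)} In $H_g$, for every $g\geq2$,
\[
\scl(t_0)=\frac{g}{2(g+1)(2g+1)} .
\]

\textup{(c)} In $H_g$, for $1\leq h\leq g-1$,
\[
\scl(t_h)\geq\frac{8h(g-h)-(2g+1)}{(2g+1)(2g-3)} .
\]
For $h=1$ the right side is $3/(2g+1)$, and equality holds whenever $2g+2=u^2+uv+v^2$ for some integers $u,v$.
\end{mainthm}

The same bounds control the number of nodes in a family of curves.

\begin{cor}
Consider a semistable family of hyperelliptic curves of genus $g\geq2$ over a complex projective curve of genus $b$. Suppose that the total space is smooth, that there are $s$ singular fibers, and that $2b-2+s>0$. Then the total number $\delta$ of nodes in the fibers satisfies
\[
\delta\leq\Big(2g+3+\frac1g\Big)(2b-2+s),
\]
and for every $g$ some family attains equality. If $g=2$, the numbers $\delta_0$ and $\delta_1$ of nonseparating and separating nodes satisfy
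\[
2\delta_0+9\delta_1\leq15(2b-2+s),\qquad \delta_0+12\delta_1\leq10(2b-2+s).
\]
\end{cor}

The constant in the higher genus Szpiro inequalities of Bogomolov, Katzarkov and Pantev \cite{bkp} and of Beauville \cite{beauville} is $4g+2$. For hyperelliptic families the corollary roughly halves it.

The method comes from Bene's calculation of $\int\kappa_1\psi^{2g-2}$ over the locus of hyperelliptic Weierstrass points \cite{bene}. There $\kappa_1$ is traded for Witten's cycle of fatgraphs with a degenerate vertex. The hyperelliptic locus is described by graphs on the quotient sphere, and the two are intersected at the chain level. The intersection has two components, according to whether the degenerate vertex is moved or fixed by the involution. Local multiplicities are read off from the expansions of that vertex.

We carry out this program with measured foliations in place of fatgraphs. The cycle of degenerate vertices again has two parts, and we keep them separate. What we extract from the expansions of a vertex is a sign. Rotating a quadratic differential always passes from one expansion to the other in the same sense around the cycle. It follows that certain rectangles meet each part nonnegatively, and this one-sided statement gives a two-sided bound of Milnor--Wood type. The resulting quasimorphisms supply the lower bounds in the theorem. The matching upper bounds come from Chebyshev polynomials, Latt\`es maps, one family of sextics, and compact Shimura curves.

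\subsection{Comments}

Our quasimorphisms measure the change in argument of a modular function along a path. The model is the relation between the Dedekind $\eta$-function and the Rademacher function \cite{atiyah,bg}. Divisors of degenerate quadratic differentials were studied by means of tau functions in \cite{kz}. The fact that two successive forward flips make one positive turn around such a divisor is familiar from the theory of stability conditions \cite{bs,kq}, and it suggested Lemma \ref{lem:positive}. None of these results is used in the proofs.

\section{Stable Commutator Length}\label{sect:scl}

We recall what is needed from \cite[Chapter 2]{calegari}. The \emph{defect} of a function $\phi\colon G\to\R$ on a group is $\sup|\phi(xy)-\phi(x)-\phi(y)|$, and $\phi$ is a \emph{quasimorphism} if its defect is finite. It is \emph{homogeneous} if $\phi(x^m)=m\phi(x)$ for all $m\in\Z$. A homogeneous quasimorphism is a class function, is additive on commuting elements, and vanishes on torsion. For any quasimorphism $\phi$, the limit $\bar\phi(x)=\lim\phi(x^m)/m$ is a homogeneous quasimorphism with at most twice the defect.

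Suppose that $G$ has finite abelianization. Bavard's duality theorem \cite{bavard} states that
\begin{equation}\label{eq:bavard}
\scl(x)=\tfrac12\sup_\phi|\phi(x)|,
\end{equation}
where $\phi$ runs over the homogeneous quasimorphisms of defect at most one. The same formula defines a seminorm on formal real linear combinations of elements of $G$. Upper bounds come from surfaces. Let $B$ be a compact oriented surface with $\chi(B)<0$, and let a homomorphism $\pi_1(B)\to G$ send the boundary loops to $x_1,\dots,x_s$. Then
\begin{equation}\label{eq:surface}
\scl(x_1+\dots+x_s)\leq-\chi(B)/2 .
\end{equation}

\subsection{The Hyperelliptic Mapping Class Group}

Let $\Gamma_n$ be the mapping class group of the oriented sphere with $n$ unordered marked points. We always assume $n\geq6$. Write $\sigma$ for a half twist exchanging two marked points. For $2\leq k\leq n-2$, write $T_k$ for the Dehn twist about a curve enclosing $k$ of them. Up to conjugacy, $T_2=\sigma^2$ and $T_k=T_{n-k}$.

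By the theorem of Birman and Hilden (see \cite[\S9.4]{fm}), $\Gamma_{2g+2}$ is the quotient of $H_g$ by the hyperelliptic involution $\iota$. Under this map
\begin{equation}\label{eq:bh}
t_0\mapsto\sigma,\qquad t_h\mapsto T_{2h+1}^2,\qquad t_c\,t_{\iota c}\mapsto T_k\quad(k\text{ even}),
\end{equation}
where $c$ is a curve disjoint from $\iota c$. Both groups have finite abelianization. Since $\iota$ is central of order two, they have the same homogeneous quasimorphisms, with the same defects. We may therefore compute $\scl$ in $\Gamma_n$.

\section{The Space of Quadratic Differentials}

\subsection{Measured Foliations}\label{sect:mf}

Let $\cT$ be the Teichm\"uller space of the sphere with $n$ marked points. Let $\cQ\to\cT$ be the bundle of nonzero quadratic differentials with at most simple poles at the marked points and no other poles. The \emph{singular points} of $q\in\cQ$ are its zeros together with all the marked points. We regard them as the vertices of the horizontal foliation, so that a simple pole is univalent and a simple zero is trivalent.

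Let $\MF$ be the space of nonzero measured foliations up to isotopy and Whitehead moves \cite{flp}. A Whitehead move collapses a saddle connection joining two distinct vertices that are not both marked, or is the inverse of such a collapse. The projectivization $\PMF$ is a sphere of dimension $2n-7$. Write $\hor(q)\in\MF$ for the horizontal foliation of $q$, with transverse measure $|\im\sqrt q|$.

Two foliations $F,F'$ \emph{fill} if $i(F,G)+i(F',G)>0$ for all $G\in\MF$. This is an open condition. The invariant foliations of pseudo-Anosov maps are dense in $\MF$, and each of them fills with every foliation not proportional to it.

\begin{thm}[Hubbard--Masur \cite{hm}, Gardiner--Masur \cite{gm}]\label{thm:hm}
The projection to $\cT$ and the map $\hor$ define a homeomorphism $\cQ\to\cT\times\MF$. The map $q\mapsto(\hor(q),\hor(-q))$ is a homeomorphism from $\cQ$ onto the set of filling pairs.
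\end{thm}

Thus $\cQ_F=\hor^{-1}(F)$ is an open cell. We write $q(F,F')$ for the differential attached to a filling pair, so that $q(F',F)=-q(F,F')$.

\subsection{Periods and Rank}

Let $\nu(q)\leq 2n-4$ be the number of singular points of $q$. An arc joining singular points, and otherwise avoiding them, has a period $\int\sqrt q$, defined up to sign. Such arcs span a rational vector space $V(q)$, the anti-invariant part of the relative homology of the double cover on which $\sqrt q$ is defined. Its dimension is $\nu(q)-2$. On the open set $\nu=2n-4$, the periods of a basis are holomorphic local coordinates \cite{veech}.

Let $\Lambda(q)\subset\R$ be the group generated by the imaginary parts of the periods of arcs. These numbers are the signed transverse measures of the arcs, so $\Lambda(q)$ is determined by the horizontal foliation. A Whitehead move does not change it. Indeed, the collapsed edge has transverse measure zero, and an arc crossing that edge can be cut there and its pieces prolonged along the edge to a vertex. Hence $\Lambda(q)$ depends only on $F=\hor(q)\in\MF$. We denote it by $\Lambda(F)$ and call the dimension of its rational span the \emph{rank} of $F$. Then
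\begin{equation}\label{eq:rank}
\rk F=\nu(q)-2-\dim\{v\in V(q): \text{the period of $v$ is real}\}.
\end{equation}
A horizontal saddle connection gives a nonzero element of the last space.

We say that $F$ has \emph{full rank} if $\rk F=2n-6$. In that case every $q\in\cQ_F$ has $\nu(q)=2n-4$, and no nonzero class in $V(q)$ has real period.

Call $q$ \emph{generic} if $\nu(q)=2n-4$ and any two linearly independent classes in $V(q)$ have periods that are linearly independent over $\R$. In period coordinates, genericity of $q$ and full rank of $\hor(\pm q)$ fail only on a countable union of real hypersurfaces. These conditions therefore hold on a residual subset of $\cQ$. Multiplying $q$ by $e^{i\tau}$ multiplies all periods by $e^{i\tau/2}$, so \eqref{eq:rank} gives the following.

\begin{lemma}\label{lem:generic}
If $q$ is generic, then $\hor(e^{i\tau}q)$ has rank at least $2n-7$ for every $\tau\in\R$, and full rank for all but countably many $\tau$.
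\end{lemma}

\section{Combinatorial Cycles}

\subsection{The Cycles $D_1$ and $D_2$}

In homogeneous coordinates on $\CP^1$, a point of $\cQ$ has the form
\[
q=\frac{P(X,Y)}{f(X,Y)}\,(X\,dY-Y\,dX)^2 ,
\]
where $f$ is a binary form of degree $n$ vanishing at the marked points and $P$ is a binary form of degree $n-4$. The pair $(f,P)$ is determined up to $SL_2(\C)$ and a common scalar. The invariants $\Res(f,P)$, $\disc P$ and $\disc f$ have total degrees $2n-4$, $2n-10$ and $2n-2$. Consequently
\[
\Phi_1=\frac{\Res(f,P)^{n-1}}{(\disc f)^{n-2}},
\qquad
\Phi_2=\frac{(\disc P)^{n-1}}{(\disc f)^{n-5}}
\]
are well defined $\Gamma_n$-invariant holomorphic functions on $\cQ$. They satisfy $\Phi_j(\zeta q)=\zeta^{N_j}\Phi_j(q)$, where
\[
N_1=n(n-1),\qquad N_2=2(n-1)(n-5).
\]
Both degrees are even, so $\Phi_j(-q)=\Phi_j(q)$.

\begin{defn}
Let $D_j\subset\cQ$ be the zero set of $\Phi_j$, and put $D=D_1\cup D_2=\{\nu<2n-4\}$. A foliation $F$ is \emph{clean} if $\cQ_F$ is disjoint from $D$.
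\end{defn}

Foliations of full rank are clean. A general point of $D_1$ has a bivalent marked vertex, and a general point of $D_2$ has an unmarked $4$-valent vertex. For $n=2g+2$, these lift to the hyperelliptic curve as one $4$-valent vertex fixed by $\iota$, and as two $4$-valent vertices exchanged by $\iota$. They are the counterparts of the two components found in \cite{bene}.

\subsection{Expansions of a Degenerate Vertex}

Suppose that $q_0\in D_j$ has $\nu(q_0)=2n-5$. Near its degenerate vertex, the differentials close to $q_0$ have the form
\[
A(w)\,\frac{w-u}{w}\,dw^2\quad(j=1),\qquad A(w)\,(w^2-u)\,dw^2\quad(j=2).
\]
Here the nonvanishing function $A$, the number $u$ and the local coordinate $w$ depend holomorphically on the differential. The function $\Phi_j$ is $u^{n-1}$ times a unit. Up to sign, the period of the short arc joining the two nearby vertices is
\begin{equation}\label{eq:vanishing}
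u\int_0^1\sqrt{A(xu)\,\frac{x-1}{x}}\;dx,
\qquad\text{respectively}\qquad
u\int_{-1}^1\sqrt{A(x\sqrt u)\,(x^2-1)}\;dx .
\end{equation}
In both cases this \emph{vanishing period} is $u$ times a holomorphic unit. The next lemma continues it along a whole cell $\cQ_F$.

\begin{lemma}\label{lem:period}
Suppose that $\rk F=2n-7$ and that $\cQ_F$ meets $D_j$. Then each $q\in\cQ_F$ has a neighborhood $U$ in $\cQ$ carrying a holomorphic function $z$ with these properties.
\begin{enumerate}
\item[\textup{(i)}] The function $\Phi_j$ is $z^{n-1}$ times a unit, and $z$ vanishes exactly on $U\cap D$.
\item[\textup{(ii)}] On $U\setminus D$, the function $z$ is locally the period of a fixed rational class.
\item[\textup{(iii)}] The function $z$ is real on $U\cap\cQ_F$.
\item[\textup{(iv)}] At a point of $\cQ_F$ lying in two such neighborhoods, the two germs $z$ differ by a nonzero rational factor.
\end{enumerate}
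\end{lemma}

\begin{proof}
Let $q_0\in\cQ_F\cap D_j$. By \eqref{eq:rank}, $\nu(q_0)=2n-5$ and $q_0$ has no horizontal saddle connection. The only Whitehead moves that apply to its foliation are the two expansions of the degenerate vertex. Each expansion has exactly one saddle connection, and the only move that applies to it is the collapse of that edge. So every $q\in\cQ_F$ is of one of two kinds. Either it has the same vertices as $q_0$, or it lies off $D$ and has a horizontal saddle connection $e$.

For $q$ of the first kind, let $z$ be the vanishing period \eqref{eq:vanishing}. For $q$ of the second kind, let $z$ be the period of $e$, and take $U$ disjoint from $D$ and so small that $z\neq0$ on $U$. This gives (i) and (ii).

Choose $U$ so that $U\cap\cQ_F$ is connected. On this set $\im z$ is continuous, takes values in the countable group $\Lambda(F)$, and vanishes at $q$. This gives (iii).

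Finally, consider a point of $\cQ_F$ in two neighborhoods. If it lies on $D$, both germs are the vanishing period. If not, both are periods of nonzero classes whose periods at that point are real. By \eqref{eq:rank} such classes span a line, which gives (iv).
\end{proof}

\subsection{Intersections with Rectangles}

Consider a map from a rectangle to $\cQ$ whose boundary avoids $D_j$. Its intersection number with $D_j$ is, up to the factor $n-1$, the winding number of $\Phi_j$ along the counterclockwise boundary. The following is the main technical lemma of the paper.

\begin{lemma}\label{lem:positive}
Let $q$ be generic, put $G_\tau=\hor(e^{i\tau}q)$, and suppose that $G_0$ and $G_\pi$ have full rank. Let $R\colon[0,\pi]\times[0,1]\to\cQ$ be continuous, with
\[
\hor R(\tau,r)=G_\tau,\qquad R(\tau,0)=e^{i\tau}q,\qquad R(\tau,1)\notin D
\]
for all $\tau$ and $r$. Then the winding number of $\Phi_j\circ R$ along the boundary of the rectangle is nonnegative.
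\end{lemma}

\begin{proof}
Call $\tau$ \emph{regular} if $G_\tau$ has full rank. Regular values are dense by Lemma \ref{lem:generic}, and the vertical segment over a regular value is mapped off $D$. For regular $\tau<\tau'$, let $I(\tau,\tau')$ be the winding number along the boundary of $[\tau,\tau']\times[0,1]$. This is additive under subdivision. By compactness, it suffices to show that every $\tau_0\in[0,\pi]$ has a neighborhood $J$ such that $I(\tau,\tau')\geq0$ for all regular $\tau<\tau'$ in $J$.

If the segment over $\tau_0$ is mapped off $D_j$, then so are the nearby segments, and $I=0$. Otherwise $\tau_0$ is not regular, and $F=G_{\tau_0}$ has rank $2n-7$ by Lemma \ref{lem:generic}. Subdivide the segment into finitely many pieces, each mapped into one of the neighborhoods of Lemma \ref{lem:period}. By (iv), we can rescale the functions $z$ one after another so that their germs agree at the points of subdivision. For a small interval $J$ around $\tau_0$, this gives a continuous function $z(\tau,r)$ on $J\times[0,1]$. By (i), $I(\tau,\tau')$ is $n-1$ times the winding number of $z$.

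The numbers $z(\tau_0,0)$ and $z(\tau_0,1)$ are real by (iii) and nonzero by (i). We normalize the first to be $1$. Then (ii) gives
\[
z(\tau,0)=e^{i(\tau-\tau_0)/2}.
\]
Shrink $J$ so that $\re z>0$ along the bottom edge and $\re z\neq0$ along the top edge.

Over a regular $\tau$, the number $z(\tau,r)$ is the period of a nonzero rational class, so it is never real. Hence $\im z$ has the sign of $\tau-\tau_0$ on the entire vertical segment.

If $\tau$ and $\tau'$ lie on the same side of $\tau_0$, the boundary values of $z$ avoid one half of the imaginary axis, and the winding number is $0$. Now let $\tau<\tau_0<\tau'$. Along the bottom edge, $z$ passes from the lower to the upper half plane through the positive real axis. It stays in the upper half plane along the right edge. It returns to the lower half plane along the top edge, and stays there along the left edge. The winding number is $0$ if $\re z>0$ on the top edge and $1$ if $\re z<0$ there.
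\end{proof}

\section{The Quasimorphisms}

Fix $j\in\{1,2\}$ and write $\Phi=\Phi_j$ and $N=N_j$. If $F$ is clean, then $\frac1{2\pi}\arg\Phi$ has a continuous branch $\theta_F$ on the cell $\cQ_F$. For a filling pair of clean foliations with chosen branches, put
\[
a(F,F')=\theta_F\big(q(F,F')\big)-\theta_{F'}\big(q(F',F)\big).
\]
This is an integer because $\Phi(-q)=\Phi(q)$, and $a(F',F)=-a(F,F')$.

\subsection{Triples of Foliations}

For three clean foliations that fill in pairs, the integer
\[
c(F_0,F_1,F_2)=a(F_0,F_1)+a(F_1,F_2)+a(F_2,F_0)
\]
is alternating and does not depend on the branches.

\begin{thm}\label{thm:triangle}
For every such triple, $|c(F_0,F_1,F_2)|\leq N/2$.
\end{thm}

\begin{proof}
As $c$ is alternating, it is enough to prove $c\geq-N/2$. Write $q_{kl}=q(F_k,F_l)$ and $\theta_k=\theta_{F_k}$, with indices modulo $3$.

We first move the triple into general position. The number $c$ is the sum of the three differences $\theta_k(q_{k,k+1})-\theta_k(q_{k,k-1})$. Each is the change in $\frac1{2\pi}\arg\Phi$ along a compact path in $\cQ_{F_k}$. By Theorem \ref{thm:hm}, these paths can be deformed continuously with the triple. Being an integer, $c$ is locally constant on the set of clean triples that fill in pairs.

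We may therefore assume that $q_{12}$ is generic and that $F_1$ and $F_2$ have full rank. By Theorem \ref{thm:hm}, the foliations $G_\tau=\hor(e^{i\tau}q_{12})$ form an embedded circle in $\PMF$, which is nowhere dense. Close to $F_0$ there is thus a pseudo-Anosov foliation whose projective class is off this circle. It fills with every $G_\tau$, and by compactness so do all nearby foliations. Since foliations of full rank are dense, we may assume that $F_0$ is clean and fills with every $G_\tau$.

Now $G_0=F_1$ and $G_\pi=F_2$. The path $\beta(\tau)=q(G_\tau,F_0)$, $0\leq\tau\leq\pi$, runs from $q_{10}$ to $q_{20}$. Its negative lies in $\cQ_{F_0}$, so it avoids $D$. The paths $e^{i\tau}q_{12}$ and $\beta(\tau)$ have the same projection to $\MF$. A homotopy between their projections to $\cT$ therefore gives a rectangle $R$ as in Lemma \ref{lem:positive}, with top edge $\beta$. Its four edges, taken counterclockwise from the bottom, contribute
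\[
\frac N2,\qquad
\theta_2(q_{20})-\theta_2(q_{21}),\qquad
\theta_0(q_{01})-\theta_0(q_{02}),\qquad
\theta_1(q_{12})-\theta_1(q_{10})
\]
to the winding number of $\Phi$. The sum is $N/2+c$, and it is nonnegative by the lemma.
\end{proof}

\subsection{Construction of the Quasimorphisms}

\begin{lemma}\label{lem:base}
Given finitely many foliations, there is a clean $F$ that fills with each of them and with $\gamma F$ for every $\gamma\neq1$ in $\Gamma_n$.
\end{lemma}

\begin{proof}
The foliations filling with a given one form an open dense set. We claim that for $\gamma\neq1$ the open set of $F$ filling with $\gamma F$ is also dense. If not, $\gamma$ fixes every pseudo-Anosov class in some nonempty open $O\subset\PMF$. It then fixes all of $O$, and in particular every simple closed curve in $O$. By the Alexander method \cite[\S2.3]{fm}, some finite set of curves has trivial pointwise stabilizer in $\Gamma_n$. A high power of a pseudo-Anosov map with attracting point in $O$ carries this set into $O$. Hence $\gamma=1$, which proves the claim.

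The map $\hor$ is continuous and open. By Baire's theorem, some $q\in\cQ$ has a horizontal foliation of full rank that satisfies all these countably many conditions.
\end{proof}

Take $F$ as in the lemma, the given foliations being the $E_k$ of Section \ref{sect:twists}. Its stabilizer is trivial, so after choosing $\theta_F$ we can set $\theta_{\gamma F}=\theta_F\circ\gamma^{-1}$. Define
\[
\varphi_j(1)=0,\qquad \varphi_j(\gamma)=a(F,\gamma F)\quad(\gamma\neq1).
\]
Then $a(\gamma F,\gamma'F)=\varphi_j(\gamma^{-1}\gamma')$ and $\varphi_j(\gamma^{-1})=-\varphi_j(\gamma)$. The quantity
\[
\varphi_j(\gamma)+\varphi_j(\gamma')-\varphi_j(\gamma\gamma')
\]
vanishes if one of $\gamma$, $\gamma'$, $\gamma\gamma'$ is trivial, and otherwise equals $c(F,\gamma F,\gamma\gamma'F)$. By Theorem \ref{thm:triangle}, $\varphi_j$ has defect at most $N_j/2$. Its homogenization $\bar\varphi_j$ has defect at most $N_j$.

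\begin{lemma}\label{lem:value}
Let $E$ be a clean foliation that fills with $F$, and let $T\in\Gamma_n$ be an element of infinite order with $TE=E$. Then $\bar\varphi_j(T)$ is the winding number of $\Phi_j$ along any path in $\cQ_E$ from a point $q$ to $Tq$.
\end{lemma}

\begin{proof}
Call this winding number $\mu$, so that $\theta_E\circ T=\theta_E+\mu$. Since $q(E,T^mF)=T^mq(E,F)$, we have $a(E,T^mF)=a(E,F)+m\mu$. Hence $c(F,E,T^mF)=m\mu-\varphi_j(T^m)$, and this is bounded by Theorem \ref{thm:triangle}.
\end{proof}

\section{Calculations}

We now evaluate the two quasimorphisms on Dehn twists.

\begin{thm}\label{thm:qm}
For $n\geq6$ there are homogeneous quasimorphisms $\phi_1,\phi_2$ on $\Gamma_n$, each of defect at most one, such that for $2\leq k\leq n-2$
\[
\phi_1(T_k)=\frac{k(n-k)}{n(n-1)},
\qquad
\phi_2(T_k)=\frac{2k(n-k)-3(n-1)}{(n-1)(n-5)} .
\]
\end{thm}

This is proved in Section \ref{sect:twists}. Section \ref{sect:families} gives the upper bounds, and the main theorem and its corollary are deduced in Sections \ref{sect:proof} and \ref{sect:szpiro}.

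\subsection{The Values on Dehn Twists}\label{sect:twists}

We need a clean foliation fixed by $T_k$. For each $k\geq2$, we first build a sphere with a quadratic differential having $k$ simple poles, $k-2$ simple zeros, and one double pole surrounded by a half-infinite horizontal cylinder.

For $k=2$, fold the boundary circle of such a cylinder onto a segment. For $k\geq3$, start from a differential on the sphere with $k+1$ simple poles, $k-3$ simple zeros, and no horizontal saddle connection. Slit it along an initial segment of the horizontal ray from one pole, and attach the cylinder along the slit. That pole becomes a regular point, and the tip of the slit becomes a simple zero. The only horizontal saddle connection is now the boundary of the cylinder. It joins two poles if $k=2$ and is a loop if $k\geq3$.

Take the spheres with $k$ and with $n-k$ simple poles, scaled so that their cylinders have the same circumference. Near the double poles, choose coordinates $x,y$ in which the differentials are the same multiple of $dx^2/x^2$ and $dy^2/y^2$. Plumb by $xy=\epsilon$. For small $\epsilon\neq0$ this gives a differential $q_\epsilon$ with $n$ simple poles and $n-4$ simple zeros.

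Fix $|\epsilon|$ and let $E_k$ be the horizontal foliation. No Whitehead move applies to it, since its vertices cannot be expanded and its two saddle connections cannot be collapsed. So $E_k$ is clean. As $\epsilon$ turns once around $0$, the cylinder is sheared through one full turn. This traces a path in $\cQ_{E_k}$ from a point $q$ to $T_k^{\pm1}q$, with a sign that does not depend on $k$. By Lemma \ref{lem:value},
\[
\bar\varphi_j(T_k)=\pm\ord_{\epsilon=0}\Phi_j(q_\epsilon).
\]

The total space of the plumbing family is the blow-up of $\CP^1\times\{\epsilon\}$-disc at one point, and we take the exceptional curve to be the sphere with $k$ poles. In a suitable affine coordinate, its $k$ poles and $k-2$ zeros are then located at points $\epsilon\,\alpha_i(\epsilon)$, where the $\alpha_i$ are holomorphic and the values $\alpha_i(0)$ are distinct. The remaining zeros and poles have distinct, finite, nonzero limits. With $f$ monic, the leading coefficient of $P$ has a nonzero limit, because $q_\epsilon$ converges to the given differential on the other sphere. Therefore
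\begin{gather*}
\ord\disc f=k(k-1),\qquad \ord\Res(f,P)=k(k-2),\\
\ord\disc P=(k-2)(k-3).
\end{gather*}
It follows that
\begin{align*}
\ord\Phi_1&=(n-1)k(k-2)-(n-2)k(k-1)=-k(n-k),\\
\ord\Phi_2&=(n-1)(k-2)(k-3)-(n-5)k(k-1)=-2\big(2k(n-k)-3(n-1)\big).
\end{align*}
Taking $\phi_j=\mp\bar\varphi_j/N_j$ proves Theorem \ref{thm:qm}. \qed

\subsection{Extremal Families}\label{sect:families}

A holomorphic family of $n$ distinct points on $\CP^1$ over a punctured curve $B$ gives a homomorphism $\pi_1(B)\to\Gamma_n$, to which \eqref{eq:surface} applies. We use two local models. Two points that meet transversally contribute $T_2=\sigma^2$ to the local monodromy. A cluster modeled on $x^k=\epsilon$ contributes a $k$th root of $T_k$, which for $k=2$ is $\sigma$. Contributions of different clusters in one fiber commute.

\emph{Chebyshev polynomials.} Let $C$ be the polynomial with $C(w+w^{-1})=w^{n-1}+w^{1-n}$. It has $n-2$ simple critical points, all with critical value $\pm2$, and $x=2$ is a simple root of $C(x)=2$. The roots of
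\begin{equation}\label{eq:cheb}
(x-2)\big(C(x)-\lambda\big)
\end{equation}
are distinct for $\lambda\neq\pm2,\infty$. The monodromies at $\lambda=2$ and $\lambda=-2$ are products of commuting half twists, $(n-2)+2=n$ of them in total.

Substitute $\lambda=2+w^{1-n}$ and rescale $x$ by $w$. The family then extends over $w=0$, where it is a regular $(n-1)$-gon with its center. The new base is a sphere with $n$ punctures, and the monodromies at the punctures contain $n(n-1)$ half twists in total. By \eqref{eq:surface},
\begin{equation}\label{eq:up1}
\scl(\sigma)\leq\frac{n-2}{2n(n-1)} .
\end{equation}
This is the bound of \cite{cms}.

\emph{Latt\`es maps.} Let $\omega=e^{2\pi i/3}$, and suppose that $n=u^2+uv+v^2=|u-v\omega|^2$. Multiplication by $u-v\omega$ on $\C/\Z[\omega]$ descends to a rational map $L$ of degree $n$ on the quotient by $\langle\omega\rangle$. Its critical values lie among the three cone points, and all its critical points have local degree $3$. By the Riemann--Hurwitz formula there are $n-1$ critical points. The fibers of $L$ form a family over the thrice punctured sphere, and each critical point contributes a cube root of $T_3$. Thus
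\begin{equation}\label{eq:up2}
\scl(T_3)\leq\frac3{2(n-1)} .
\end{equation}

\emph{A family of sextics.} The roots of $(x^3-1)(x^3-\lambda)$ form a family over $\CP^1\setminus\{0,1,\infty\}$. At $\lambda=1$ three pairs of points meet transversally. At $0$ and at $\infty$ the monodromy is a cube root of $T_3$. So $\scl(6\sigma+\frac23T_3)\leq\frac12$ in $\Gamma_6$. By \eqref{eq:bh},
\begin{equation}\label{eq:up3}
\scl\big(6t_0+\tfrac13t_1\big)\leq\tfrac12\quad\text{in }\Mod_2 .
\end{equation}

\emph{Shimura curves.} Let $S$ be a Shimura curve parametrizing principally polarized abelian surfaces with multiplication by a maximal order in an indefinite rational quaternion division algebra, with a sufficiently fine level structure. The curve $S$ is compact, its very general member is a simple abelian surface, and its Hodge bundle has degree $e=-\chi(S)>0$ (see \cite[Chapter 9]{bl} and \cite{vz}). Increasing the level if necessary, we can choose symmetric theta divisors over all of $S$. They form a family of stable curves of genus two, of compact type, with smooth general fiber and with the same Hodge bundle.

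Mumford's relation $10\lambda=\delta_0+2\delta_1$ \cite{mumford} shows that this family has $5e$ separating nodes, counted with multiplicity. In particular it has at most $5e$ singular fibers. Removing them leaves a base $B$ with $-\chi(B)\leq6e$. The boundary monodromies are conjugate to positive powers of $t_1$ whose exponents sum to $5e$. By \eqref{eq:surface}, $5e\scl(t_1)\leq3e$, that is,
\begin{equation}\label{eq:up4}
\scl(t_1)\leq\tfrac35\quad\text{in }\Mod_2 .
\end{equation}

\subsection{Proof of the Main Theorem}\label{sect:proof}

Put $n=2g+2$ and regard $\phi_1,\phi_2$ as quasimorphisms on $H_g$. By \eqref{eq:bh} and Theorem \ref{thm:qm},
\begin{align*}
\phi_1(t_0)&=\frac{g}{(g+1)(2g+1)},&
\phi_1(t_h)&=\frac{(2h+1)(2g-2h+1)}{(g+1)(2g+1)},\\
\phi_2(t_0)&=\frac1{2(2g+1)},&
\phi_2(t_h)&=2\cdot\frac{8h(g-h)-(2g+1)}{(2g+1)(2g-3)} .
\end{align*}
Part (b) follows from \eqref{eq:bavard} applied to $\phi_1$, together with \eqref{eq:up1}. The inequality in (c) follows from \eqref{eq:bavard} applied to $\phi_2$. The equality in (c) follows from \eqref{eq:up2}, since $t_1$ maps to $T_3^2$.

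For (a), the given product of twists has the same stable commutator length as the formal sum $m_0t_0+m_1t_1$, because its factors commute. When $g=2$,
\[
\phi_1(m_0t_0+m_1t_1)=\frac{2m_0+9m_1}{15},\qquad
\phi_2(m_0t_0+m_1t_1)=\frac{m_0+12m_1}{10},
\]
so \eqref{eq:genus2} is a lower bound. By \eqref{eq:up1}, \eqref{eq:up3} and \eqref{eq:up4}, the seminorm $\scl$ is at most $\frac12$ at the three points
\[
(m_0,m_1)=\big(\tfrac{15}2,0\big),\qquad\big(6,\tfrac13\big),\qquad\big(0,\tfrac56\big).
\]
The function \eqref{eq:genus2} equals $\frac12$ at these points. It is linear on each of the two cones spanned by consecutive points, and these cones cover the quadrant $m_0,m_1\geq0$. By convexity of $\scl$, the function \eqref{eq:genus2} is also an upper bound. \qed

\subsection{The Szpiro Inequality}\label{sect:szpiro}

We now prove the corollary. Let $B$ be the base with the $s$ critical values removed, so that $-\chi(B)=2b-2+s$. The monodromy takes values in $H_g$. Around each puncture it is a product of commuting positive twists, one for each node, and the system of vanishing cycles is invariant under $\iota$ up to isotopy. By \eqref{eq:bavard} and \eqref{eq:surface}, the values of $\phi_j$ on the local monodromies add up to at most $2b-2+s$. For $g=2$ this gives the two stated inequalities.

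In general, a vanishing cycle is either symmetric or one of a pair exchanged by $\iota$. By \eqref{eq:bh}, the contribution of a node to $n(n-1)\phi_1$ is $n-2$ if its cycle is symmetric and nonseparating. It is $2k(n-k)$ if the cycle is separating, and $\frac12k(n-k)$ if the cycle is one of a pair, for some $k$ with $2\leq k\leq n-2$. Each of these is at least $n-2$. Hence
\[
\delta\leq\frac{n(n-1)}{n-2}\,(2b-2+s)=\Big(2g+3+\frac1g\Big)(2b-2+s).
\]

For equality, take the family \eqref{eq:cheb} over the $n$-punctured $w$-sphere. After a finite unramified cover of this base, of degree $d$ say, the double covers branched at the $n$ points form a family with semistable reduction. All its vanishing cycles are symmetric and nonseparating. It has $\delta=d\,n(n-1)$ and $2b-2+s=d(n-2)$. \qed

\section{Concluding Remarks}

The values of $\phi_1$ can be checked by an independent route. The stabilizer of a marked point in $\Gamma_n$ is the braid group on $n-1$ strands modulo its center. The exponent sum divided by $(n-1)(n-2)$, minus the fractional Dehn twist coefficient \cite{malyutin}, is a homogeneous quasimorphism of defect at most one on this group. On the twist about $k$ strands it takes the value $k(k-1)/((n-1)(n-2))$. Averaging over the choice of marked point gives $k(n-k)/(n(n-1))$, in agreement with Theorem \ref{thm:qm}. We know no such description of $\phi_2$. Since $\frac12\phi_1(t_1)=\frac3{10}$ in genus two, the cycle $D_2$ is what determines the separating twist.

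Two questions are left open. The first is the value of $\scl(t_h)$ in $H_g$ outside the cases covered by the theorem. We do not know whether the bound in (c) is always attained. The second is the value of $\scl(t_0)$ in the full group $\Mod_g$ for $g\geq3$. Monden \cite{monden2} has shown that for $g\geq8$ it is strictly smaller than the hyperelliptic value. Our argument does not extend directly, because the functions $\Phi_j$ exist only thanks to the discriminant of the branch points.

\end{document}
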